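\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\bX}{\overline X}
\newcommand{\bD}{\overline D}
\newcommand{\bJ}{\overline J}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\title{A Torelli theorem in families for symplectic log Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A symplectic log Calabi--Yau pair is determined by homological data. We prove a version of this Torelli theorem for families. For every such pair on a rational surface, the symplectic mapping class group of the pair is the fundamental group of the moduli stack of K\"ahler pairs. Unless a root system attached to the pair has a summand $E_6$, $E_7$ or $E_8$, this stack is a classifying space for the whole symplectomorphism group. As an application we compute the symplectic mapping class groups of the Milnor fibres of the three simple elliptic hypersurface singularities. The main tool is an infinitesimal Abel theorem for pseudoholomorphic spheres.
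\end{abstract}

\tableofcontents

\section{Introduction}

Rational surfaces with an anticanonical cycle are classified by their periods, by work of Looijenga \cite{Lo81} and Gross, Hacking and Keel \cite{GHK2}; see also \cite{Fr}. Their symplectic counterparts were introduced by Li and Mak \cite{LM}. Li, Min and Ning \cite{LMN} proved a symplectic Torelli theorem: the intersection lattice, the classes of the components and the symplectic class determine the pair up to symplectomorphism. They used it to count divisors and toric actions. The two conjectures on almost toric fibrations discussed there have since been proved \cite{LMN2,Sch}.

The holomorphic Torelli theorem describes a moduli space, whereas the symplectic one describes only a set of isomorphism classes. This paper supplies the missing topology. We ask whether every \emph{family} of symplectic pairs comes from algebraic geometry, and whether it does so in only one way. Equivalently, we ask for the symplectomorphism group of a pair.

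\subsection{Symplectomorphisms of log Calabi--Yau pairs}

Throughout, a \textbf{symplectic log Calabi--Yau pair} $(X,\omega,D)$ is a symplectic rational surface with a symplectic divisor $D=D_1\cup\dots\cup D_k$ dual to $c_1$, whose components are embedded and meet positively and $\omega$-orthogonally. Either $D$ is a torus (an \textbf{elliptic pair}) or it is a cycle of $k\ge2$ spheres (a \textbf{Looijenga pair}). Let $\Symp(X,D)$ be the group of symplectomorphisms preserving $D$. Let $\Symp_h(X,D)$ be the subgroup which acts trivially on $H_2(X)$ and on the dual graph of $D$. It has finite index.

Let $\cM=\cM(X,\omega,D)$ be the moduli stack of \textbf{marked K\"ahler pairs}. These are rational surfaces $Y$ with an anticanonical curve $C$, together with compatible identifications of $H_2(Y)$ with $H_2(X)$ and of the dual graph of $C$ with that of $D$, such that $[\omega]$ is a K\"ahler class. We write $\cM$ also for the homotopy type of this stack. A family of K\"ahler pairs is a family of symplectic pairs, so there is a \textbf{monodromy map}
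\[
\mu:\cM\longrightarrow B\Symp_h(X,D).
\]
A \textbf{root} is the class of a smoothly embedded sphere with square $-2$ and $c_1=0$. The roots orthogonal to $[\omega]$ and to every $D_l$ form a finite simply laced root system $R$. The pair is of \textbf{type $E$} if $R$ has a summand $E_6$, $E_7$ or $E_8$. For generic $[\omega]$ the system $R$ is empty.

\begin{thm}\label{thm:main}
Let $(X,\omega,D)$ be a symplectic log Calabi--Yau pair.
\begin{enumerate}
\item The map $\mu$ is $2$-connected. In particular
\[
\pi_0\Symp_h(X,D)\cong\pi_1(\cM),
\]
and $\pi_2(\cM)\to\pi_1\Symp_h(X,D)$ is onto.
\item If the pair is not of type $E$, then $\mu$ is a weak homotopy equivalence.
\end{enumerate}
The same statements hold for $\Symp(X,D)$ and the stack of unmarked K\"ahler pairs.
\end{thm}

There is no restriction on $b_2(X)$, on the symplectic class, or on the signature of $D$. For pairs of type $E$ we do not determine whether $\mu$ is an equivalence in higher degrees.

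\subsection{Period domains and Milnor fibres}

For a Looijenga pair put
\[
T^{\rm reg}=\{\chi\in\Hom(H_2(X),\CC^*)\mid \chi(\alpha)\ne1\text{ for all }\alpha\in R\}.
\]
The torus $(\CC^*)^k$ acts on it through the intersection numbers with the $D_l$.

\begin{cor}\label{cor:looijenga}
For every Looijenga pair, $\pi_0\Symp_h(X,D)$ is the quotient of $\pi_1(T^{\rm reg})$ by the image of $\pi_1((\CC^*)^k)$. If $R=\emptyset$, this is $H^2(X;\ZZ)/\langle D_1,\dots,D_k\rangle$. If the pair is not of type $E$, the identity component of $\Symp(X,D)$ is weakly equivalent to a torus of dimension $b_1(X\setminus D)$.
\end{cor}

For instance, take the monotone cubic surface with a triangle of lines. Then $\Symp_h(X,D)$ is weakly equivalent to a discrete group, namely the fundamental group of the set of regular elements in a maximal torus of $PSO_8(\CC)$.

Elliptic pairs on del Pezzo surfaces compactify the Milnor fibres of simple elliptic singularities.

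\begin{cor}\label{cor:milnor}
Let $U$ be the Milnor fibre of a singularity $\widetilde E_6$, $\widetilde E_7$ or $\widetilde E_8$, for example of $x^3+y^3+z^3$. Let $S^-$ be the part of negative weight in the base of the versal deformation, and $\Sigma\subset S^-$ the discriminant. Then the monodromy
\[
\pi_1(S^-\setminus\Sigma)\longrightarrow\pi_0\Symp_c(U)
\]
is an isomorphism. In particular $\pi_0\Symp_c(U)$ is finitely presented.
\end{cor}

The simplest case of the theorem is a parametric form of Sikorav's isotopy theorem for cubics \cite{Sik}.

\begin{cor}\label{cor:cubic}
The space of smooth complex cubics in $\CP^2$ is weakly equivalent to the space of connected embedded symplectic surfaces of degree three.
\end{cor}

\subsection{Earlier work and the method of proof}

The comparison of symplectomorphism groups with spaces of almost complex structures goes back to Gromov \cite{Gr} and McDuff \cite{McD}. It was related to complex moduli by Abreu, Granja and Kitchloo for rational ruled surfaces \cite{AGK}, and by Anjos, K\k{e}dra and Pinsonnault for up to four balls in $\CP^2$ and for suitably small balls \cite{AKP1,AKP2}. Evans \cite{Ev} and Wu \cite{Wu} computed the groups of small del Pezzo surfaces and of the $A_n$ Milnor fibres. For closed surfaces with $c_1\cdot[\omega]>0$, Li, Li and Wu \cite{LLW} computed the symplectic Torelli group in types $A$ and $D$, and proved generation by Dehn twists in general. Hacking and Keating \cite{HK} used mirror symmetry to construct and distinguish many symplectomorphisms of open log Calabi--Yau surfaces. Theorem \ref{thm:main} gives the complete mapping class group for every compact pair, including those of type $E$.

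We present almost complex structures on $(X,D)$ as blow-ups of a simple pair $(\bX,\bD)$ at points of $\bD$ (Sections \ref{sec:acs} and \ref{sec:tower}). The class $[\omega]$ tames the result unless the points lie on a \emph{wall}, where a root of $R$ becomes effective. For integrable structures the walls are linear, by Abel's theorem. In Section \ref{sec:walls} we show that Abel's theorem survives infinitesimally, with variable coefficients. As a result the walls are $C^1$ hypersurfaces that meet like root hyperplanes. Moreover their intersections cannot be created or destroyed by deforming the structure on $\bX$, except possibly for intersections of rank at least three in type $E$. Stratified Morse theory finishes the proof in Section \ref{sec:morse}.

\section{Almost complex structures on log Calabi--Yau pairs}\label{sec:acs}

\subsection{Families}

An almost complex structure $J$ on a pair is always assumed to make $D$ holomorphic and to be tamed by some symplectic form with canonical class $K=-[D]$. A \emph{curve} is closed and irreducible. A class $a$ is \textbf{admissible} if it contains a symplectic form making $(X,D)$ a log Calabi--Yau pair. We say that $a$ \emph{tames} $J$ if some form in $a$ does. This condition is $C^0$-open in $J$, and it is open and convex in $a$.

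Let $\cA_a$ be the sheaf of smooth families of marked pairs $(X,D,J)$ with $J$ tamed by $a$, and $\cM_a\subset\cA_a$ the subsheaf of integrable families. By the Nakai--Moishezon criterion, $\cM_{[\omega]}=\cM$. We identify these sheaves with their representing spaces \cite[\S2.4]{MW}. Thus an inclusion is $m$-connected if every family over a disc of dimension at most $m$, lying in the subsheaf near the boundary, can be deformed into it relative to the boundary.

We interpolate between almost complex structures linearly in the Cayley coordinate $(J+J_0)^{-1}(J-J_0)$. This preserves common invariant subspaces, and it preserves tameness by a form compatible with $J_0$.

\begin{lemma}\label{lem:cutoff}
Let $Z$ be a point or a closed surface in $X$, and let $\omega_0$ tame $J$. Let $\omega_1$ be a closed form taming $J$ near $Z$, with the same pullback to $Z$ as $\omega_0$. Then some taming form in $[\omega_0]$ equals $\omega_1$ near $Z$.
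\end{lemma}

\begin{proof}
Let $r$ be the distance to $Z$. Write $\omega_0-\omega_1=d\beta$ with $\beta=O(r)$. Choose a function $h$ which rises from $0$ near $Z$ to $1$ inside a small tube, with $|dh|\le\varepsilon/r$. Then $\omega_1+d(h\beta)$ is within $O(\varepsilon)$ of a convex combination of $\omega_0$ and $\omega_1$.
\end{proof}

\begin{prop}\label{prop:BSymp}
The component of $\cA_{[\omega]}$ containing the given pair is a classifying space for $\Symp_h(X,D)$.
\end{prop}

\begin{proof}
Consider families carrying both $J$ and a taming form in $[\omega]$ for which $D$ is orthogonal. For fixed $J$ these forms make up a convex set, which is non-empty by Lemma \ref{lem:cutoff} applied at the nodes. For a fixed form, the possible $J$ make up a contractible set. So both forgetful maps are weak equivalences. Finally, families of orthogonal pairs with constant symplectic class are locally trivial, by Moser's argument relative to $D$; compare \cite[\S2.1]{LMN}.
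\end{proof}

So $\mu$ is the inclusion $\cM_{[\omega]}\subset\cA_{[\omega]}$. We shall see that both spaces are connected.

\subsection{Local modifications}

\begin{lemma}\label{lem:straighten}
In a compact family of almost complex $4$-manifolds, let $Z$ be a family of points or of embedded curves. Suppose $J$ is integrable near $Z$ for parameters near a closed set $S$. If $Z$ is a point, we may be given two transverse curves through it. If $Z$ is a curve, we may be given finitely many points of $Z$ near which $J$ is integrable, and curves transverse to $Z$ there.

Then $J$ can be made integrable near $Z$ by an arbitrarily $C^0$-small deformation supported arbitrarily close to $Z$. The deformation keeps $Z$ and the given curves holomorphic, and is trivial over $S$ and near the given points of a curve $Z$. If $Z$ is an exceptional sphere and the family is a blow-up near $S$, we can arrange that the new family is a blow-up.
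\end{lemma}

\begin{proof}
Choose a tubular neighbourhood of $Z$ whose derivative along $Z$ is complex linear, in which the given curves are linear, and which is holomorphic near the given points. Such germs form a contractible space. The complex linear part of the normal Cauchy--Riemann operator defines an integrable structure $J^0$ on the normal bundle.

Where $J$ is integrable near $Z$, its pullback $J^\lambda$ under fibrewise multiplication by $\lambda\in(0,1]$ is integrable and extends smoothly to $J^0$ at $\lambda=0$. Let $\lambda$ be a function of the parameter, equal to $1$ near $S$ and supported where $J$ is integrable near $Z$. Then $J^\lambda=J$ along $Z$, and we interpolate between the two in a thin tube. For the last statement, choose the tubular neighbourhood to be holomorphic near $S$ and take $\lambda=0$.
\end{proof}

Applying this first to the nodes and then to the components, we can make $J$ integrable near $D$.

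\begin{lemma}\label{lem:blow}
Suppose $J$ is integrable near a point, and let $E$ be the exceptional curve of the blow-up. If $J$ is tamed, so is the blow-up. If a class $a$ tames the blow-up, then $a+(a\cdot E)E$ tames $J$.
\end{lemma}

\begin{proof}
For the first statement, add to the pulled back form a small multiple of a curvature form of $\mathcal O(-E)$ which is positive on $E$ and supported near it. For the second, let $z$ be holomorphic coordinates at the point and $p$ the projection to $E$. By Lemma \ref{lem:cutoff} we may assume that the taming form $\omega$ equals $p^*(\omega|_E)+i\partial\bar\partial|z|^2$ near $E$. Off $E$ this has a potential $\varphi$ tending to $-\infty$ at $z=0$. Replace $\varphi$ by a regularized maximum of $\varphi$ and $|z|^2-N$, with $N$ large.
\end{proof}

The next lemma is the tame inflation of McDuff \cite{McD} and Bu\c se \cite{Bu}. We include a proof, since the original arguments need an extra hypothesis along the curve \cite{CPP}.

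\begin{lemma}\label{lem:inflate}
Let $\omega$ tame $J$, let $Z$ be an embedded curve, and let $t>0$ satisfy $\omega(Z)+tZ^2>0$. Then $[\omega]+t[Z]$ tames $J$.
\end{lemma}

\begin{proof}
Take a tubular neighbourhood with complex linear derivative along $Z$. Let $p$ be its projection and $r$ its radius. Let $\theta$ be an angular form with fibre integral one and $d\theta=-(Z^2/\omega(Z))\,p^*(\omega|_Z)$. It splits a vector $v$ into horizontal and vertical parts $v_T,v_N$. Since $J$ is within $O(r)$ of the structure defined by $\theta$,
\[
(dr\wedge\theta)(v,Jv)\ge |v_N|^2/(4\pi r)-\kappa r|v|^2
\]
for a constant $\kappa$. Choose a non-increasing function $h(r)$, supported in $r<\varepsilon$ and of the form $1-cr^2$ near $0$, such that $r|h'|\le\varepsilon$ everywhere and $|h'|\ge r/\varepsilon$ wherever $h\ge\varepsilon$. One can take $h$ linear in $\log r$ over a long range. With $\lambda=-tZ^2/\omega(Z)<1$, the form
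\[
\omega-t\,d(h\theta)=\omega-\lambda h\,p^*(\omega|_Z)+t|h'|\,dr\wedge\theta
\]
represents $[\omega]+t[Z]$. Where $h<\varepsilon$, its value on $(v,Jv)$ is at least $\omega(v,Jv)-O(\varepsilon)|v|^2$. Where $h\ge\varepsilon$, the value is at least
\[
c'|v_T|^2-\kappa'|v||v_N|+t|v_N|^2/(4\pi\varepsilon)-O(\varepsilon)|v|^2,
\]
with $c'>0$ and $\kappa'$ independent of $\varepsilon$. Both are positive for small $\varepsilon$.
\end{proof}

\subsection{Reduced classes and the tame cone}

Until Section \ref{sec:proof} we assume $X=\CP^2\#n\overline{\CP}{}^2$. After scaling, an admissible class is \textbf{reduced} in some basis $H,E_1,\dots,E_n$ with $K=-3H+\sum E_i$ \cite{LL01}; see \cite[\S2.4]{LMN}. This means
\[
a=H-\sum\delta_iE_i,\qquad \delta_1\ge\dots\ge\delta_n>0,\qquad\delta_1+\delta_2+\delta_3\le1,
\]
where $\delta_i=0$ for $i>n$. Put $F=H-E_1$, and write the class of a curve as $dH-\sum b_iE_i$. The next lemma is a variant of lemmas of Chen \cite{Ch} and Zhang \cite{Zh}.

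\begin{lemma}\label{lem:curves}
Let $a$ be reduced, admissible and positive on all $J$-curves, and let $n\ge1$. Every curve $C$ has $F\cdot C\ge0$, and is an embedded sphere if $F\cdot C\le1$. If $d\ge1$, then $0\le b_i\le d$. If $d\le0$, then $C$ has one of the forms
\[
-mH+(m+1)E_1-\sum_{j\in S}E_j\quad(m\ge0),\qquad E_i-\sum_{j\in S}E_j\quad(i\ge2).
\]
We call $1$, respectively $i$, the \textbf{leading index} of $C$. All elements of $S$ exceed it.
\end{lemma}

\begin{proof}
Adjunction gives $\sum b_i(b_i-1)\le(d-1)(d-2)$, with equality only for embedded spheres. If $d\ge1$, this shows $b_i\le d$, and forces equality when $b_1\ge d-1$.

Let $d=-m\le0$ and put $c_i=\max(-b_i,0)$. Positivity of area gives $\sum c_i\delta_i>m$. Suppose that all $c_i\le m$. Then $\sum c_i\ge3m+1$, because $a$ is reduced, and so $m\ge1$. Adjunction now gives $\sum c_i^2\le m^2+1$. On the other hand $\sum c_i^2>m^2$, because $\sum\delta_i^2<1$. So equality holds throughout, and $A=-mH+\sum c_iE_i$ satisfies $A^2=K\cdot A=-1$ and $a\cdot(K-A)<0$. By the wall crossing formula \cite{LL01}, $A$ has non-zero Gromov--Taubes invariant. Hence $H\cdot A\ge0$, a contradiction.

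So some $c_i\ge m+1$. Adjunction forces $c_i=m+1$ and $b_j\in\{0,1\}$ for $j\ne i$, and $C$ is an embedded sphere. Positivity of area gives $i=1$ when $m\ge1$, and $j>i$ for $j\in S$.

It remains to see that $b_i\ge0$ when $d\ge1$. The exceptional class $E_i$ is represented by an effective divisor. For $i\ge2$ its components have $F$-degree $0$, hence $d\ge0$, hence $d=0$. So $C$ is not among them and $b_i\ge0$. If $b_1<0$, then $C$ is a component of the divisor representing $E_1$. This is impossible, as $F\cdot C\ge2$.
\end{proof}

A curve $C\not\subset D$ has $c_1(C)\ge0$. By adjunction it is an exceptional sphere, or a $(-2)$-sphere disjoint from $D$, or it has $C^2\ge0$. An admissible class is positive on curves of the first and third kinds, and on the components of $D$. The following criterion is in the spirit of \cite{Zh,LLW}.

\begin{prop}\label{prop:cone}
An admissible class $a$ tames $J$ if and only if it is positive on every $J$-holomorphic $(-2)$-sphere disjoint from $D$.
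\end{prop}

\begin{proof}
Suppose it is, so that $a$ is positive on all curves. Let $\mathcal C$ be the convex cone spanned by embedded curves. We claim that $a$ lies in its interior. This is clear for $n=0$.

Take a reduced basis. The classes $F$, $E_1$, and $E_i,F-E_i$ for $i\ge2$ are effective of $F$-degree at most one. So they lie in $\mathcal C$, by Lemma \ref{lem:curves}. This proves the claim for $n\le2$. For $n\ge3$, put $K_q=-3H+E_1+\dots+E_q$. Then $-K_q=D+\sum_{i>q}E_i\in\mathcal C$, and
\[
a=(1-\delta_1-\delta_2-\delta_3)(F+E_1)+(\delta_1-\delta_2)F+(\delta_2-\delta_3)(2F+E_1-E_2)+\sum_{q=3}^n(\delta_q-\delta_{q+1})(-K_q).
\]
If one of the first three coefficients is positive, then $a-\varepsilon(F+D)\in\mathcal C$ for small $\varepsilon$. Otherwise $\delta_1=\dots=\delta_q=1/3>\delta_{q+1}$ for some $3\le q\le8$. The Weyl group of $K_q^\perp\subset\langle H,E_1,\dots,E_q\rangle$ then carries the basis to other reduced bases. So the orbit of $F$ lies in $\mathcal C$. Its sum is a positive multiple of $-K_q$, and again $a-\varepsilon(F+D)\in\mathcal C$. Now $F+D$ is a positive combination of $D$, $E_i$ and $F-E_i$ $(i\ge2)$, which span $H_2(X;\RR)$. This proves the claim.

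Let $\omega'$ tame $J$. For small $\varepsilon$ we have $a=\varepsilon[\omega']+\sum t_jZ_j$, with $t_j>0$ and embedded curves $Z_j$. Every class on the segment from $\varepsilon[\omega']$ to $a$ is positive on all the $Z_j$. So we can reach $a$ by many small applications of Lemma \ref{lem:inflate}, staying close to the segment.
\end{proof}

\section{Reduction to a rigid pair}\label{sec:tower}

\subsection{Blow-up presentations}

The hyperplanes orthogonal to roots are locally finite in the positive cone. By Proposition \ref{prop:cone}, $\cA_a$ does not change when $a=[\omega]$ is moved slightly within $R^\perp$. We may therefore assume that \emph{every root of zero area lies in $R$}. Fix a reduced basis. Then $R$ is generated by those of the classes $H-E_1-E_2-E_3$ and $E_i-E_{i+1}$ which have zero area \cite{LW,LLW}.

The pair is of type $E$ exactly when $\delta_1=\dots=\delta_q=1/3>\delta_{q+1}$ with $q\in\{6,7,8\}$. The positive roots in $R$ are differences $E_i-E_j$ $(i<j)$ and \emph{lines} $H-E_i-E_j-E_l$. In type $E$ there are also conics through six of the first $q$ points and, if $q=8$, cubics through all eight which are double at one of them. An \textbf{$R$-curve} is a $(-2)$-sphere with class in $R$.

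Call an index \textbf{toric} if it is the leading index of a component of $D$. Let $I$ be the set of non-toric indices. Pairing with these components shows two things. The largest index occurring in a root of $R$ is non-toric, and $E_i-E_j\in R$ implies $i,j\in I$.

\begin{lemma}\label{lem:contract}
Every compact family in $\cA_a$ has a $C^0$-small deformation to a family which is integrable near $D$, and which is obtained from a family of pairs $(\bX,\bD)$ by blowing up smooth points of the divisor, with exceptional classes $E_i$, $i\in I$, in increasing order. The deformation is trivial on a closed set near which the family already has this form.
\end{lemma}

\begin{proof}
Make $J$ integrable near $D$. Suppose the classes $E_j$ with $j\in I$, $j>i$ have been contracted, and let $i\in I$. By Lemma \ref{lem:blow} the resulting surface is tamed by the reduced class obtained by deleting these $\delta_j$.

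Consider an effective divisor in the class $E_i$. By Lemma \ref{lem:curves} it has a component $C$ with leading index $i$. Since $i$ is non-toric, $C$ is not contained in $D$, and $c_1(C)\ge0$. So $C=E_i$, or $C=E_i-E_j$ with $j$ toric. In the second case $C\cdot D=0$, while $C$ meets the component with leading index $j$, which is absurd.

So $E_i$ is an exceptional sphere meeting $D$ once, transversally, at a smooth point. Apply Lemma \ref{lem:straighten} relative to this point, and contract. The deformation is supported away from the divisor, so it lifts to a small deformation on $X$.
\end{proof}

In $\bX$ every index is toric. Pairing with the components of $\bD$, in decreasing order of the leading index, shows that
\begin{equation}\label{eq:rigid}
\text{no non-zero class in }H_2(\bX)\text{ is orthogonal to all components of }\bD.
\end{equation}
In particular $\bX=\CP^2$ for an elliptic pair. By Proposition \ref{prop:cone}, every structure $\bJ$ on $(\bX,\bD)$ is tamed by every admissible class.

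Let $\cB$ be the sheaf of families $(\bX,\bD,\bJ)$ which are integrable near $\bD$. For $i\in I$, let $P_i$ be the smooth locus in $\bD$ of the component which corresponds to the one meeting $E_i$. Put $P=\prod_{i\in I}P_i$. It is a product of copies of $\CC^*$ or of an elliptic curve. For $x\in P$, let $X_x$ be the blow-up of $\bX$ at the points $x_i$ in increasing order, each taken on the proper transform of $\bD$. The points may coincide. Let $\cU$ be the sheaf of families $(\bJ,x)$ such that $X_x$ has no $R$-curve.

\begin{prop}\label{prop:tower}
Every curve in $X_x$ has $a\cdot C\ge0$, with equality only for $R$-curves. Blowing up defines a weak equivalence $\cU\to\cA_a$, under which $\cM_a$ corresponds to the integrable $\bJ$.
\end{prop}

\begin{proof}
Two classes with the same leading index intersect negatively. So by Lemma \ref{lem:curves} every curve in $\bX$ outside $\bD$ has $d\ge1$. It follows that every curve in $X_x$ is a component of $D$, or has class $E_i$ or $E_i-E_j$ with $i<j$, or has $d\ge1$ and $0\le b_i\le d$. In the last case
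\begin{equation}\label{eq:area}
a\cdot C\ \ge\ d-d(\delta_1-\delta_3)-d(\delta_2-\delta_3)-\delta_3\sum b_i\ \ge\ \delta_3\,c_1(C).
\end{equation}
So $(-2)$-spheres disjoint from $D$ have non-negative area, which gives the first statement. By Lemma \ref{lem:blow} and Proposition \ref{prop:cone}, $a$ tames $X_x$ exactly when there is no $R$-curve. Lemma \ref{lem:contract} gives the weak equivalence. In an integrable family the curves $E_i$ can be contracted without any deformation.
\end{proof}

\subsection{Rigid pairs}

\begin{prop}\label{prop:base}
The inclusion of the integrable families into $\cB$ is a weak equivalence, and $\cB$ is connected.
\end{prop}

\begin{proof}
By Lemma \ref{lem:straighten} we may replace $\cB$ by the sheaf of all structures on $(\bX,\bD)$. For a pair satisfying \eqref{eq:rigid}, the assertion is invariant under blowing up a node, by Lemmas \ref{lem:straighten} and \ref{lem:blow}. Also, if Proposition \ref{prop:tower} is applied to a pair with $R=\emptyset$, then $\cU$ is a $P$-bundle over $\cB$, and similarly for integrable families. The assertions for the total space and for the base are then equivalent.

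\emph{Cycles.} The pair is diffeomorphic to a holomorphic one \cite{LM}. After blowing up nodes it becomes a blow-up of a toric pair at smooth points of the boundary \cite[Proposition 1.3]{GHK1}. Use an admissible class in which these exceptional curves are very small. By the remarks above we are reduced to a toric pair. Any two toric pairs have a common toric blow-up, so it is enough to treat $S^2\times S^2$ with its square of spheres.

Here both ruling classes are represented by components of the divisor, so neither can degenerate. The two holomorphic foliations \cite{Gr} identify the surface with the product of two adjacent components, and $J$ preserves the tangent spaces of both factors. Interpolate from $J$ to the product complex structure. All these structures are tamed by a product form, and nothing changes if $J$ is integrable.

\emph{The plane cubic.} Blow up one point of the cubic. The surface is then ruled by holomorphic spheres \cite{Gr}, with a smooth projection $\pi$ to $S^2$. The restriction $\pi|_D$ has degree two and preserves orientation, except at four simple tangencies with distinct fibres. The complex structures on the fibres make $\pi$ a smooth $\CP^1$-bundle.

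Near each tangency choose a base coordinate $z$ and a projective fibre coordinate $y$, holomorphic where the family is integrable, in which $D$ is $z=g(y)=y^2+O(|y|^3)$. Let $\lambda$ be a function of the parameter as in Lemma \ref{lem:straighten}, supported where $J$ is integrable. In a tiny neighbourhood of the tangency replace $g$ by $\lambda^{-2}g(\lambda y)$, meaning $y^2$ when $\lambda=0$. This is a $C^1$-small isotopy $D_s$, creating no new tangencies, to a surface $D'$ which is holomorphic in the coordinates $(z,y)$ near each tangency.

Choose a complex structure on $S^2$ for which the coordinates $z$ are holomorphic. Holomorphic structures on the $\CP^1$-bundle form an affine space, and making $D'$ holomorphic is an affine condition. It can be met locally on $S^2$, hence globally by a partition of unity. We obtain an integrable $J'$, and we can take $J'=J$ over the closed set where the family is to be kept fixed.

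Let $\omega$ tame $J$, and let $\sigma$ be an area form on $S^2$. For large $c$, the form $\omega+c\pi^*\sigma$ tames both $J$ and $J'$, and all the $D_s$ are symplectic for it. So $J$ and $J'$ are joined by tame structures making $D_s$ holomorphic.

In both cases the integrable families form a connected stack.
\end{proof}

\section{The walls}\label{sec:walls}

Fix a family in $\cB$ over a compact contractible manifold $W$, and trivialize the factors $P_i$ compatibly with their translation structures. Put $Q=W\times P$, with a metric that is translation invariant on $P$. Write $X_p$ for the blow-up at $p=(w,x)\in Q$. The letter $\kappa$ denotes constants which depend on the family but not on $p$.

The $R$-curves in $X_p$ span a negative definite lattice. So they form an $ADE$ configuration, and they are the simple roots of a root subsystem $\Phi_p\subset R$. By Proposition \ref{prop:tower}, a positive root of $R$ is effective exactly when it lies in $\Phi_p$. Define the \textbf{wall}
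\[
\Delta_\alpha=\{p\in Q\mid\alpha\in\Phi_p\},\qquad \Delta=\bigcup_{\alpha\in R}\Delta_\alpha .
\]
Walls are closed, by Gromov compactness.

\subsection{An infinitesimal Abel theorem}

The line bundle $K(\bD)$ is topologically trivial. Choose a smooth nowhere vanishing section $\Omega$, depending smoothly on $w$. It is a $(2,0)$-form on $\bX\setminus\bD$. Near $\bD$ it is a smooth multiple of a holomorphic form with a logarithmic pole. Hence
\[
d\Omega=\sigma\wedge\Omega+\tau\wedge\overline\Omega,
\]
where the $(0,1)$-form $\sigma$ and the $(1,0)$-form $\tau$ are smooth on all of $\bX$. The pullback of $\Omega$ to $X_p$ has the same properties with respect to $D$.

For a holomorphic sphere $u$, let $V_u$ be the space of functions $f:S^2\to\CC$ with
\begin{equation}\label{eq:f}
\bar\partial f+f\,u^*\sigma+\bar f\,u^*\bar\tau=0.
\end{equation}
This is a real linear Cauchy--Riemann equation on the trivial bundle. So evaluation at any point is an isomorphism $V_u\cong\CC$ \cite{HLS}. The same is then true of the continuous solutions on a tree of spheres. For a $(1,0)$-form $\eta$ on $S^2$, put $L\eta=d\eta-u^*\sigma\wedge\eta-u^*\tau\wedge\bar\eta$. Then
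\begin{equation}\label{eq:stokes}
d\re(f\eta)=\re(f\,L\eta)\quad(f\in V_u),\qquad u^*(\mathcal L_\xi\Omega)=L(u^*\iota_\xi\Omega)
\end{equation}
for any vector field $\xi$. The first identity follows from \eqref{eq:f}, and the second from Cartan's formula and $u^*\Omega=0$.

Let $u$ parametrize an $R$-curve $C\subset X_p$. Lift $v\in T_pQ$ to a vector field $\tilde v$ along the fibre $X_p$ of the family, and define $\ell_C:V_u\to T_p^*Q$ by
\[
\ell_C(f)(v)=\re\int_{S^2}f\,u^*(\mathcal L_{\tilde v}\Omega).
\]
By \eqref{eq:stokes} this does not depend on the lift. A nearby surface is holomorphic exactly when $\Omega$ vanishes on it. So $L$ is the normal Cauchy--Riemann operator of $C$. It is injective, its cokernel is dual to $V_u$, and $\ell_C$ is the obstruction to deforming $C$ in a given direction of $Q$.

Each connected component of the configuration of $R$-curves is a tree, and so has a two-dimensional space $V$ of continuous solutions. For a root $\alpha=\sum n_iC_i$ supported on this component, we put $\ell_\alpha=\sum n_i\ell_{C_i}:V\to T_p^*Q$.

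\begin{lemma}\label{lem:harnack}
Consider holomorphic spheres $u$ of bounded area in a compact tamed family. Let $\psi_{z,z'}$ be the meromorphic form on $S^2$ with simple poles of residues $1,-1$ at $z,z'$. Then
\[
\int_{S^2}|du|\,|\psi_{z,z'}|\le\kappa,\qquad\max|f|\le\kappa\min|f|\quad(f\in V_u).
\]
Suppose $p_\nu\to p$, that $\alpha$ is represented by an $R$-curve in $X_{p_\nu}$, and that $f_\nu$ is a solution on it with $\max|f_\nu|=1$. Then a subsequence of $\ell_\alpha(f_\nu)$ converges to $\ell_\alpha(f)$, for some non-zero $f\in V$.
\end{lemma}

\begin{proof}
Identify $S^2\setminus\{z,z'\}$ with $\RR\times S^1$. The integral becomes $\int|du|$. Divide the cylinder into a bounded number of subcylinders of small energy. On each of them, the energy of a piece of unit length decays exponentially with the distance from the ends \cite[Lemma 4.7.3]{MS}. The Cauchy--Schwarz inequality on these pieces gives the first bound.

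We have $|\bar\partial\log f|\le\kappa|du|$. By Cauchy's formula, $\log f(z)-\log f(z')$ is a constant multiple of $\int\psi_{z,z'}\wedge\bar\partial\log f$. This gives the second bound.

For the last statement, pass to a Gromov limit. Its image consists of $R$-curves. Away from the nodes of the domain, $f_\nu$ subconverges to a solution bounded above and below, which extends over the punctures. The means of $\log f_\nu$ over the two ends of a neck differ by at most $\kappa\int_{\rm neck}|du_\nu|$. This tends to zero as the energy of the neck does, by the same decay. So the limit is continuous. By uniqueness it is pulled back from some $f\in V$. No area is lost in the necks, so the integrals converge.
\end{proof}

A \textbf{cluster} is a maximal set of indices $i\in I$ with the same point $x_i$. Write a root as $A-\sum_{i\in I}m_iE_i$ with $A\in H_2(\bX)$.

\begin{lemma}[Infinitesimal Abel theorem]\label{lem:abel}
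Let $C$ be an $R$-curve which is not contracted in $\bX$, and $u$ its projection. Let $\nu_z$ be the contact order of $u$ with $\bD$ at $z\in u^{-1}(\bD)$. If $\dot x$ moves each cluster as a whole, then
\begin{equation}\label{eq:abel}
\ell_C(f)(0,\dot x)=\sum_{z}\nu_z\re\big(f(z)\,\vartheta(\dot x_{u(z)})\big),
\end{equation}
where $\vartheta$ is a fixed multiple of the residue of $\Omega$. Moreover $|\ell_C(f)(\dot w,0)|\le\kappa|\dot w|\max|f|$.
\end{lemma}

The norm of $\vartheta$ in the invariant metric is bounded above and below. The sum of the $\nu_z$ over a cluster equals the sum of the $m_i$ over it, because $C$ is disjoint from $D$.

\begin{proof}
Choose a vector field $\xi$ on $\bX$ which is supported near the clusters, tangent to $\bD$, and holomorphic near each cluster with value $\dot x$ there. It induces a lift of $(0,\dot x)$ to the blow-ups. The form $\eta=u^*\iota_\xi\Omega$ has simple poles at the points $z$, and its residue there is $\pm\nu_z$ times the residue of $\Omega$ evaluated on $\dot x$. So \eqref{eq:abel} follows from \eqref{eq:stokes} and Stokes' theorem.

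For the second statement, lift a unit vector $\dot w$ to a vector field $v$ on the family $\bX$. We choose $v$ fibrewise holomorphic near the nodes, and near the rest of $\bD$ a combination, by a partition of unity, of fibrewise holomorphic lifts tangent to $\bD$. It moves the points $x_i$ with bounded speed in the invariant metric. We correct this by a field $\xi$ as above, which contributes a bounded amount. So it suffices to bound $\int|u^*\mathcal L_v\Omega|$.

Near the nodes $\mathcal L_v\Omega$ has type $(2,0)$ and pulls back to zero. Near the rest of $\bD$ it is a smooth form plus $\gamma\wedge dy/y$, where $\gamma$ is smooth and $y$ is a local equation of $\bD$. Let $h$ be the logarithm of the squared norm of the section defining $\bD$, composed with $u$. Then $|u^*(dy/y)|\le\kappa(|\partial h|+|du|)$. The Laplacian of $h$ is a sum of point masses at the points $z$ and a term $O(|du|^2)$. So it is a signed measure of total mass zero and bounded variation. Therefore $\partial h$ is a superposition, of bounded mass, of the forms $\psi_{z,z'}$. Lemma \ref{lem:harnack} bounds $\int|du|\,|\partial h|$.
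\end{proof}

\subsection{Regularity of the walls}

\begin{prop}\label{prop:wall}
Each $\Delta_\alpha$ is a $C^1$-submanifold of codimension two, with conormal space $\ell_\alpha(V)$. For a conormal vector $\lambda$, let $\lambda_j$ be its $x_j$-component. Then $\lambda_j=0$ if $m_j=0$, and $|\lambda|\le\kappa|\lambda_j|$ if $|m_j|=1$.
\end{prop}

\begin{proof}
For $\alpha=E_i-E_j$ the wall is the diagonal $x_i=x_j$. Along the contracted curves, $f\Omega$ is a constant multiple of a local holomorphic logarithmic form. So $\ell_\alpha$ is the derivative of the period of this form, and the statement is clear.

Now let $\alpha$ have positive degree, and let $N\ge3$ be the largest index occurring in it. We argue by induction on $N$. We have $m_N=1$, unless $\alpha$ is a cubic which is double at the eighth point. That case follows from the others by exchanging $x_7$ and $x_8$. Indeed the exchange acts on $\Phi_p$ by the reflection in $E_7-E_8$; when $x_7=x_8$, this root lies in $\Phi_p$ and the reflection preserves $\Phi_p$.

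\emph{Step 1: the wall is a continuous graph.} Let $X'$ be obtained from $X_p$ by contracting the classes $E_i$, $i\ge N$. These lie over $\bD$, where the structure is integrable. The surface $X'$ and the image $D'$ of $D$ depend only on $w$ and the $x_i$ with $i<N$. The class $e=\alpha+E_N$ is exceptional in $X'$, and has area $\delta_N$.

All curves in $X'$ have non-negative area, and only $R$-curves have area zero. By \eqref{eq:area}, those with $c_1\ge1$ have area at least $\delta_N$. So an effective divisor in the class $e$ consists of one curve $e_0$ of area $\delta_N$ and multiplicity one, together with $R$-curves. Hence $e_0$ has the same intersection numbers with the components of $D'$ as $e$. It is not one of these components: an embedded sphere with $c_1=1$ has square $-1$, and an irreducible $D'$ has area greater than $\delta_N$. So $e_0$ meets $D'$ in a single point $\varphi\in P_N$.

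The curve $e_0$ is unique. Otherwise we could cancel the common components of two such divisors, and get a class $e_1$ with $e_1^2\ge0$, $c_1(e_1)=1$ and area $\delta_N$. By parity $e_1^2\ge1$. Then $e_1-E_N$ has area zero and non-negative square, which contradicts $a^2>0$.

By Gromov compactness, $\varphi$ depends continuously on $w$ and the $x_i$. The root $\alpha$ is effective exactly when the divisor of $e$ passes through $x_N$. Thus $\Delta_\alpha$ is the graph $x_N=\varphi$. It is independent of $x_j$ when $m_j=0$, since pulling back and pushing forward preserve effectivity.

\emph{Step 2: the derivative.} Let $O$ be the open set of parameters for which $X'$ has no $R$-curve. By induction, its complement is a finite union of $C^1$-submanifolds of codimension two. Over $O$, the class $e$ is an embedded exceptional sphere, which is automatically regular \cite{HLS}. So $\varphi$ is smooth there, $\alpha$ is represented by an $R$-curve, and $\ell_\alpha(V)$ annihilates the tangent space of the graph.

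Points at which all the $x_j$ are distinct are dense in the graph. For otherwise $\varphi\equiv x_j$ on an open set, and every motion of the clusters is tangent to the graph there. This contradicts \eqref{eq:abel}, because the projected curve has a single branch through at least one cluster.

At such points, Lemmas \ref{lem:harnack} and \ref{lem:abel} show that $|\ell_\alpha(f)|\le\kappa\max|f|$, and that the $x_j$-component has norm at least $\kappa^{-1}\max|f|$ if $m_j=1$. By Lemma \ref{lem:harnack}, the planes $\ell_\alpha(V)$ at these points converge to the plane $\ell_\alpha(V)$ at any limit point, and the bounds persist. Taking $j=N$, we see that $d\varphi$ extends continuously from $O$. Generic segments lie in $O$. Integrating along them shows that $\varphi$ is $C^1$, with the stated conormal space.
\end{proof}

\subsection{Transversality to the slices}

For a subsystem $\Psi\subset\Phi_p$, let $N_\Psi\subset T_p^*Q$ be the sum of the conormal spaces of the walls $\Delta_\alpha$, $\alpha\in\Psi$. For $\lambda\in T^*_pQ$, let $\lambda_P$ be its component along $P$.

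\begin{prop}\label{prop:slice}
Suppose that $\Psi$ has rank at most two, or that the pair is not of type $E$. Then $|\lambda|\le\kappa|\lambda_P|$ for all $\lambda\in N_\Psi$.
\end{prop}

\begin{proof}
\emph{Pairs not of type $E$.} We may take $\Psi=\Phi_p$. The $R$-curves are differences and lines. So $\lambda$ is a sum of conormal vectors to diagonals and of terms $\ell_C(f_C)$, one for each line $C$. The former have no $w$-component and vanish on motions of clusters. It therefore suffices to bound each $f_C$ by $\lambda_P$.

Two lines share at most one index, by positivity of intersections. If $\delta_1>\delta_3$, all lines contain the index $1$. Otherwise all their indices are at most $5$, and there are at most two lines. In either case, at most one index is shared by different lines.

If $i<j$ lie in one cluster, then $E_i-E_j$ is effective, so $m_i\ge m_j$ for every line. Thus each line contains an initial segment of each cluster. It follows that at most one cluster is met by more than one line, and at most one line has all its indices in that cluster. Every other line has a cluster to itself. Moving that cluster, \eqref{eq:abel} and Lemma \ref{lem:harnack} bound its $f_C$. Moving the shared cluster then bounds the remaining one.

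\emph{Type $E$.} Rank one is Proposition \ref{prop:wall}. In rank two, $N_\Psi=\ell_\alpha(V)+\ell_\beta(V')$ for any independent positive roots $\alpha,\beta$ in $\Psi$, because $\ell$ is linear in the root. All indices occurring in $R$ are non-toric, and the supports of the roots have $2$, $3$, $6$ or $8$ elements. Two distinct positive roots with the same support are cubics, and then we replace one of them by their difference. So we may assume that the supports differ, and that the support of $\beta$ is at least as large as that of $\alpha$.

There is then an index $j$ with $m_j(\alpha)=0$ and $|m_j(\beta)|=1$, and an index $i$ with $|m_i(\alpha)|=1$. By Proposition \ref{prop:wall}, $\lambda_j$ bounds the $\beta$-part of $\lambda$. After that, $\lambda_i$ bounds the $\alpha$-part.
\end{proof}

\section{Morse theory and the proofs of the main results}\label{sec:morse}

\subsection{The stratification}

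Call $p\in Q$ \textbf{transverse} if the map $\bigoplus_C\ell_C$ is injective, where $C$ runs over the $R$-curves in $X_p$. This condition is open, by Lemma \ref{lem:harnack}. It holds if $\bJ_w$ is integrable. Indeed we may then take $\Omega$ holomorphic, the solutions $f$ are constant, and the $x$-components of $\ell_\alpha$ are given by the integers $m_j$. By \eqref{eq:rigid} the vectors $(m_j)$ of distinct $R$-curves are independent.

On a compact subset of $Q$, transversality can be achieved by a $C^\infty$-small perturbation of $\bJ_w$ away from $\bD$. The contracted curves are handled by the directions in $P$. Each other curve has a point off $\bD$ and off the remaining curves, and a perturbation near this point surjects onto its obstruction space. Finitely many such perturbations suffice by compactness, and Sard's theorem applies.

\begin{prop}\label{prop:strata}
On the set of transverse points, the sets $S_\Phi=\{p\mid\Phi_p=\Phi\}$ form a Whitney stratification by smooth submanifolds. The degenerate covectors along $S_\Phi$ form finitely many smooth subbundles of the conormal bundle, of codimension at least two. If $\Phi$ has rank $r$, the normal Morse data of $Q\setminus\Delta$ along $S_\Phi$ is an $(r-1)$-connected pair.
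\end{prop}

\begin{proof}
Near $p\in S_\Phi$, the set $S_\Phi$ is the locus where all the $R$-curves persist. It is smooth of codimension $2r$, by the implicit function theorem. Identify the dual of each $V$ with $\CC$. Then $\ell$ identifies the normal space of $S_\Phi$ with $\Hom(\ZZ\Phi,\CC)$, and the tangent spaces of the walls with the root hyperplanes. Locally along $S_\Phi$ this identification is smooth.

For a subsystem $\Psi\subset\Phi$, the walls of its simple roots meet transversally near $p$, in a $C^1$-submanifold $\Delta_\Psi$. This lies in all the walls of $\Psi$, since sums of effective classes are effective. If $\Psi\subset\Psi'$ have equal rank, then $\Delta_{\Psi'}\subset\Delta_\Psi$ have equal dimension, and so they agree near $p$. Hence the strata near $p$ correspond to the flats of the root arrangement, and the closure of each is a $C^1$-submanifold containing $S_\Phi$. This implies the Whitney conditions and the statement on degenerate covectors.

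The non-degenerate covectors form a connected set. So the normal Morse data is constant along a connected stratum, and it can be computed in any transverse slice \cite[Part I, \S\S7 and 10]{GM}. We are thus free to enlarge the family and to move $p$ in its stratum.

Apply Lemma \ref{lem:straighten} to the nodes of the configuration of $R$-curves, and then to its components, relative to the locus lying over $\bD$. This is a deformation of $\bJ_w$ away from $\bD$, after which the structure is integrable near the configuration. No new $R$-curve appears along the way if the deformation is $C^0$-small. Indeed, by Gromov compactness \cite{IS} its class would lie in $\Phi$, and a non-simple positive root meets some simple root negatively. Adding perturbations as above, we put this path in a transverse family.

At the end of the path we choose the normal slice as follows. We move the points $x_i$ to account for the contracted curves. For each other curve we reglue a neighbourhood along an annulus, by a holomorphic normal vector field representing a generator of $H^1$ of the normal bundle. This is a holomorphic $r$-parameter deformation of a neighbourhood of the configuration, and it is transverse. It is therefore isomorphic to the Brieskorn simultaneous resolution \cite{Br,Ar}, in which the walls are the root hyperplanes in $\CC^r$.

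Let $M$ be their complement. By homogeneity, the normal Morse data is homotopy equivalent to $(M,M\cap\{\lambda=-1\})$ for a generic complex linear function $\lambda$. This pair is $(r-1)$-connected, by the Lefschetz theorem of Hamm and L\^e \cite{HL}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

First let $X=\CP^2\#n\overline{\CP}{}^2$. By Proposition \ref{prop:tower}, we must consider a family in $\cU$ over an $m$-disc $B^m$ which is integrable near the boundary. Here $m\le2$ in type $E$, and $m$ is arbitrary otherwise. We have to deform it in $\cU$, relative to the boundary, to an integrable family.

By Proposition \ref{prop:base}, the underlying family $\bJ$ extends over $B^m\times\RR$, with last coordinate $t$, as follows. It is the given family for $t\ge1$. It is integrable and independent of $t$ both for $t\le0$ and near $\partial B^m$. Put $Q=B^m\times\RR\times P$. The estimates of Section \ref{sec:walls} hold on $Q$, since only a compact family of structures occurs. The given points $x$ define a disc in $Q\setminus\Delta$ at the level $t=1$.

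Choose a smooth proper function $\rho\ge0$ on $P$ with bounded gradient, and put
\[
g=t+\varepsilon\rho(x).
\]
Then $|dg|\ge1$, while $|(dg)_P|=O(\varepsilon)$. Fix $\varepsilon$ so small that, by Proposition \ref{prop:slice}, $dg$ lies in none of the spaces $N_\Psi$ considered there. Choose $c$ such that $g<c$ on the given disc.

The set $\{0\le g\le c,\ t\ge-1\}$ is compact. Perturb the family slightly, away from $t\le0$ and from $\partial B^m$, so that all its points become transverse. Then perturb $g$ so that it is a stratified Morse function there. Both perturbations can be taken so small that the given disc still avoids $\Delta$, and that $dg$ still avoids those spaces $N_\Psi$. For $t\le0$ and near $\partial B^m$, the field $\partial_t$ preserves the strata and increases $g$. So these regions contain no critical points, and they cause no loss of properness in the isotopy lemma.

If the pair is not of type $E$, then $g$ has no critical points at all. By Thom's isotopy lemma, the inclusion
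\begin{equation}\label{eq:incl}
\{g\le0\}\setminus\Delta\ \subset\ \{g\le c\}\setminus\Delta
\end{equation}
is a homotopy equivalence. In type $E$, the function $g$ has finitely many critical points, all on strata of rank at least three. At each of them the Morse data of $Q\setminus\Delta$ is the product of the tangential and the normal Morse data \cite[Part I, \S10]{GM}. It is $2$-connected by Proposition \ref{prop:strata}. So \eqref{eq:incl} is $2$-connected.

Slide the boundary of the given disc into $\{g\le0\}$ along $-\partial_t$. This does not change the structures on the boundary. The disc can now be compressed into $\{g\le0\}\setminus\Delta$, where all structures are integrable. This is the required deformation.

The stack $\cM$ is connected, by Proposition \ref{prop:base} and because the integrable walls are complex hypersurfaces. Hence $\cA_{[\omega]}$ is connected, and Proposition \ref{prop:BSymp} gives (1) and (2).

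For $X=S^2\times S^2$, blow up a smooth point of $D$ with a very small size. The new exceptional class has minimal area, so it is represented by an embedded sphere for every tamed structure \cite{Pi}. The only roots of the blow-up are the two roots of $X$. By Lemmas \ref{lem:straighten} and \ref{lem:blow} and Proposition \ref{prop:cone}, the spaces $\cA$ and $\cM$ of the blow-up are equivalent to bundles over those of $X$, with the same fibre. So the theorem for the blow-up implies it for $X$.

Finally, the unmarked spaces are the homotopy quotients of $\cM$ and $\cA_{[\omega]}$ by the same finite group of changes of marking. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:looijenga}]
By the holomorphic Torelli theorem and the surjectivity of the period map \cite{GHK2,Fr}, $\cM$ is the quotient stack of $T^{\rm reg}$ by $(\CC^*)^k$. This gives the statements on $\pi_0$.

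Up to finite covers, $T^{\rm reg}$ is the product of a torus and the complement of the toric arrangement of $R$. So it is aspherical, by Paolini and Salvetti \cite{PS}. Thus $\pi_j(\cM)=0$ for $j\ge3$, and $\pi_2(\cM)$ is the kernel of $\ZZ^k\to\pi_1(T^{\rm reg})$. This is the kernel of $\ZZ^k\to H^2(X;\ZZ)$, because the corresponding subtorus acts trivially. That kernel is $H^1(X\setminus D;\ZZ)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:milnor}]
The Milnor fibre is the completion of $X\setminus D$, where $X$ is a monotone del Pezzo surface of degree $d=3$, $2$ or $1$ and $D$ is a torus. Completion does not change the weak homotopy type of $\Symp_c$. Let $\mathcal G$ be the group of symplectic automorphisms of the normal bundle of $D$ which cover area preserving maps. By the symplectic neighbourhood theorem, the homotopy fibre of $B\Symp(X,D)\to B\mathcal G$ is a union of copies of $B\Symp_c(U)$; see \cite{Ev} for both facts.

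The space $B\mathcal G$ is equivalent to the stack of genus one curves with a line bundle of degree $d$. The stack of unmarked K\"ahler pairs maps to it. By the description through periods, this map is a topological fibre bundle, and its fibre is $S^-\setminus\Sigma$ \cite{Pin,Lo78}. A $2$-connected map over a common base is $2$-connected on homotopy fibres. So Theorem \ref{thm:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
The two spaces are the homotopy fibres of
\[
\cM\to BPGL_3(\CC)\qquad\text{and}\qquad B\Symp(\CP^2,D)\to B\Symp(\CP^2).
\]
The bases are equivalent by \cite{Gr}, and the total spaces by Theorem \ref{thm:main}.
\end{proof}

\end{document}
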